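\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}
\newtheorem{fact}{Fact}
\newtheorem{prop}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\E}{\mathop{\mathbb{E}}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\ve}{\varepsilon}
\newcommand{\A}{\mathcal{A}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\ex}[1]{\Big\langle\psi\Big|\,#1\,\Big|\psi\Big\rangle}
\newcommand{\av}[1]{\left\|#1\right\|_{\mathrm{av}}}

\title{A parallel repetition theorem for entangled multiplayer games\\ with connected questions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A parallel repetition theorem says that players who cannot win a game with certainty have an exponentially small chance of winning $n$ independent instances of it. For entangled players this was recently proved for all two-player games with finite-dimensional strategies. With three or more entangled players, exponential bounds have needed special structure, such as independent or anchored questions.

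We prove exponential decay for any number of entangled players and every \emph{connected} game. These are the games in which any two possible question tuples are linked by changing one player's question at a time, and they include all games whose question distribution has full support. This gives the entangled counterpart of the classical theorem of Dinur, Harsha, Venkat and Yuen. For a fixed question distribution and fixed answer sets, value $1-\ve$ gives repeated value $\exp(-\widetilde\Omega(\ve^{3/2})\,n)$. We also prove a threshold version. Both bounds hold for commuting-operator strategies as well, so exponential decay holds for every two-player game in that model.

As in the direct product theorem of Jain and Yao, we work with the product form that a protocol retains after conditioning on success. We combine an operator version of this form with the resolvent purification from OpenAI's two-player proof and a Poincar\'e inequality.
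\end{abstract}

\section{Introduction}

In a $k$-player game $G$, a referee draws questions $(x^1,\dots,x^k)$ from a distribution $\mu$ and sends $x^j$ to player $j$. The players answer without communicating, and a predicate decides whether they win. In the repeated game $G^n$ they receive $n$ independent instances at once and must win all of them. They may correlate their answers across instances, and this can help. The \emph{parallel repetition problem} asks whether the best winning probability must still fall exponentially in $n$ whenever it is below $1$ for a single instance.

For two classical players the answer is yes, by Raz's theorem~\cite{Raz,Hol}. For more classical players, Verbitsky~\cite{Ver} showed that the repeated value tends to zero, and Dinur, Harsha, Venkat and Yuen~\cite{DHVY} obtained exponential decay for connected games. Recent work outside that class includes stretched exponential bounds for GHZ-supported games~\cite{LLM} and exponential bounds for XOR games~\cite{BM}.

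For two entangled players, exponential bounds were first obtained for restricted classes, among them projection games~\cite{DSV} and games with independent questions~\cite{CS,JPY}. Yuen~\cite{Yuen} proved polynomial decay in general, and exponential decay was established in 2026 by OpenAI~\cite{OAa,OAb}. For finite-dimensional strategies, \cite{OAb} bounds the probability of winning a fraction of the instances that exceeds the value by $\gamma$. Its rate is of order $\gamma^5$ for all question distributions and of order $\gamma^3$ for each fixed one.

Less is known for three or more entangled players. Chung, Wu and Yuen~\cite{CWY} treated independent questions, and Jain and Kundu~\cite{JK} allowed communication under the same assumption. Anchoring~\cite{BVY} obtains decay by first adding dummy questions to the game. We know of no earlier bound covering all three-player games with full support, even one that only tends to zero. The step from two players to three can change the answer: for non-signalling strategies, parallel repetition holds with two players~\cite{Hol} and fails with three~\cite{HY}.

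\subsection*{Our result}

Join two tuples in the support of $\mu$ if they differ in the question of exactly one player. The connected components of this graph are the \emph{components} of $G$, and $G$ is \emph{connected} if it has only one. Let $\lambda\in(0,1]$ be the smallest spectral gap, over the components, of the Markov chain that resamples a random player's question conditioned on the other questions. It depends only on $\mu$.

Throughout, $\omega$ denotes either the finite-dimensional entangled value or the commuting-operator value. Let $\bar\omega(G)$ be the value when the players are also told the component of their question tuple. Then $\bar\omega(G)=\omega(G)$ if $G$ is connected or $k=2$. Section~\ref{sec:prelim} has the formal definitions.

\begin{theorem}\label{thm:main}
There is an absolute constant $c>0$ with the following property. Let $G$ be a game with $k\ge2$ players and set of answer tuples $\A$. Put $s=\ln(2|\A|)$ and $\ve=1-\bar\omega(G)$, and suppose $\ve>0$. Then for every $n\geq1$:
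\begin{enumerate}
\item $\displaystyle \omega(G^n)\le\exp\left(-\frac{c\,\lambda\,\ve^{3/2}\,n}{k\,\bigl(s+k\ln(2/\ve)\bigr)}\right)$.
\item For every $\gamma>0$, any strategy wins at least $(\bar\omega(G)+\gamma)n$ instances with probability at most
$\displaystyle\exp\left(-\frac{\lambda\,\gamma^3\,n}{4608\,k\,s}\right)$.
\end{enumerate}
\end{theorem}

This settles the entangled parallel repetition problem for connected games, with no restriction on the predicate or the number of players. Games with independent questions, anchored games and games with full support are all connected. For independent questions $\lambda\ge1/k$, and part~1 recovers the dependence $\ve^{3/2}$ of~\cite{CWY} up to a logarithmic factor.

The theorem also adds to the two-player case. It gives exponential decay for every two-player game under commuting-operator strategies. For a fixed question distribution, it lowers the exponent of the gap for winning all instances from the $3$ implied by~\cite{OAb} to $3/2$, again up to a logarithm. The cubic rate in part~2 is already in~\cite{OAb} for two finite-dimensional players.

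We do not settle the problem for all multiplayer games. When $k\ge3$, a disconnected game may have $\omega(G)<\bar\omega(G)=1$, and then the theorem gives no bound. Proposition~\ref{prop:limit} shows that our main lemma is false in general with $\omega$ in place of $\bar\omega$.

\subsection*{Our techniques}

We state our main lemma in terms of a product form like the one in Jain and Yao's direct product theorem for the smooth rectangle bound~\cite{JY}. A protocol conditioned on success is no longer a protocol, but its distribution keeps the form $\frac1q\mu(x,y)u_x(m)u_y(m)$, with one factor for each party. They show that this form, together with an information bound, is enough to obtain a zero-communication protocol for a single instance.

Here the factors are commuting positive operators $F^1,\dots,F^k$. They describe a zero-communication strategy in which the players may abort, the quantum analogue of a rectangle studied in~\cite{LLR,JK}. Our main lemma is a corruption bound for these objects. If such a strategy for $G^n$ avoids aborting with probability $e^{-o(n)}$, then conditioned on not aborting it loses an expected fraction at least $\ve-o(1)$ of the instances.

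To prove the lemma, we need a single shared state that approximates the conditioned state for all question tuples of a component. The conditioned state depends on how each $F^j$ is written as $\Gamma^\dagger\Gamma$. We use the \emph{resolvent purification}, whose squared increments are bounded by increments of the operator entropy $-F\ln F$. This purification, its entropy inequality, and the idea of telescoping that inequality as questions are revealed come from OpenAI's two-player proof~\cite{OAa}. We include proofs of what we use.

Two further steps handle $k$ players. First, in each instance we hide the question of at most one player, as in~\cite{DHVY}, but we choose the $k$ hiding probabilities at random. Differentiating in these probabilities shows that all players have small influence on the state under one common distribution. Second, a Poincar\'e inequality shows that the state is close to its mean over the component. Expansion was used classically in~\cite{RR,DHVY}. Here it removes any need for quantum correlated sampling~\cite{DSV}, which relies on the Schmidt decomposition of a bipartite state. This is why the argument allows any number of players and any dimension.

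Finally, we turn a good strategy for $G^n$ into an aborting strategy by letting the players check some of their answers. Performing the check by distributed quantum search, an idea of Chung, Wu and Yuen~\cite{CWY}, gives the exponent $3/2$.

\medskip
\noindent\emph{Organization.} Section~\ref{sec:prelim} collects definitions and tools. Section~\ref{sec:proof} proves the main lemma and Theorem~\ref{thm:main}. The Appendix contains two deferred proofs.

\section{Preliminary}\label{sec:prelim}

\subsection*{Information theory}

We write $[n]=\{1,\dots,n\}$ and $\eta(t)=-t\ln t$, with $\eta(0)=0$. The function $\eta$ is concave and nonnegative on $[0,1]$. Relative entropy $\mathrm S(\cdot\|\cdot)$ is measured in nats.

\begin{fact}\label{fact:info}
Let $(X_1,\dots,X_n)\sim\mu^n$, and let $W$ be an event of probability $p>0$ on the same probability space. Let $\nu$ be the average over $i\in[n]$ of the distribution of $X_i$ given $W$. Then
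\[
\sum_x\left(\sqrt{\nu(x)}-\sqrt{\mu(x)}\right)^2\le \mathrm S(\nu\|\mu)\le\frac{\ln(1/p)}{n}.
\]
\end{fact}

The first inequality is the standard comparison of Hellinger distance with relative entropy. The second follows from convexity and the chain rule.

\subsection*{Entangled games}

A game consists of a distribution $\mu$ on a finite set $\X=\X^1\times\dots\times\X^k$, a finite set $\A=\A^1\times\dots\times\A^k$, and a predicate $V:\X\times\A\to\{0,1\}$. Superscripts index players and subscripts index instances. The tuple $x$ without its $j$th entry is $x^{-j}$. In $G^n$ the question tuples are $X_1,\dots,X_n$, and player $j$ receives $X^j=(X^j_1,\dots,X^j_n)$.

A \emph{commuting-operator strategy} consists of a unit vector $\psi$ in a Hilbert space $\HH$, pairwise commuting von Neumann algebras $\M^1,\dots,\M^k$ on $\HH$, and a POVM $\{A^j_{x^j}(a)\}_{a\in\A^j}$ in $\M^j$ for each question $x^j$. On questions $x$, the answers $a$ have probability $\langle\psi|\prod_jA^j_{x^j}(a^j)|\psi\rangle$. The strategy is \emph{finite-dimensional} if $\HH$ is a tensor product of $k$ finite-dimensional spaces and $\M^j$ is the matrix algebra of the $j$th factor. We fix one of these two models, and $\omega(G)$ is the supremum of the winning probability in it.

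\begin{definition}
An \emph{aborting strategy} for $G^n$ is defined like a strategy, except that player $j$ has positive operators $\{F^j_{X^j}(a)\}_{a\in(\A^j)^n}$ whose sum $F^j_{X^j}$ is only required to be at most the identity. The remaining outcome is an abort. The \emph{weight} of the strategy is the probability that nobody aborts. Its \emph{loss} is the expected fraction of lost instances, conditioned on nobody aborting.
\end{definition}

\begin{fact}[Quantum search~\cite{BBHT}]\label{fact:search}
There is a quantum algorithm that makes $O(\sqrt m)$ queries to a string $y\in\{0,1\}^m$, never reports a $1$ if $y=0^m$, and otherwise reports a $1$ with probability at least $2/3$.
\end{fact}

\subsection*{Components and spectral gap}

Let $\kappa(x)$ be the component containing $x$. For a component $K$, let $G_K$ be the game with $\mu$ conditioned on $K$, and put $\ve_K=1-\omega(G_K)$. Define
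\[
\bar\omega(G)=\sum_K\mu(K)\,\omega(G_K),\qquad\text{so that}\qquad \ve=1-\bar\omega(G)=\E_{x\sim\mu}\ve_{\kappa(x)}.
\]
Clearly $\omega(G)\le\bar\omega(G)$, with equality for connected games. Equality also holds when $k=2$. In that case either question determines the component, so the players can hold one state for each component and use the appropriate one.

\begin{definition}
Let $\lambda$ be the largest number in $[0,1]$ such that, for $x\sim\mu$ and every real function $f$ on the support of $\mu$,
\[
\lambda\,\E\Var\bigl(f(x)\mid\kappa(x)\bigr)\le\frac1k\sum_{j=1}^k\E\Var\bigl(f(x)\mid x^{-j}\bigr).
\]
\end{definition}

The two quadratic forms being compared act on a finite-dimensional space. Each vanishes exactly on the functions that are constant on every component, so $\lambda>0$. For product distributions the Efron--Stein inequality gives $\lambda\geq1/k$.

Summing over coordinates extends the inequality to functions with values in a Hilbert space. A conditional mean minimizes mean squared distance, so for any such functions $f,f^1,\dots,f^k$,
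\begin{equation}\label{eq:poincare}
\E_x\bigl\|f(x)-\E[f\mid\kappa(x)]\bigr\|^2\le\frac1{\lambda k}\sum_{j=1}^k\E_x\bigl\|f(x)-f^j(x^{-j})\bigr\|^2 .
\end{equation}

\subsection*{Resolvent purification}

Let $\K=L^2(0,\infty)$, and view $\HH\otimes\K$ as the space of square-integrable $\HH$-valued functions. For an operator $0\le F\le1$ on $\HH$, define $\Gamma(F):\HH\to\HH\otimes\K$ by
\[
(\Gamma(F)v)(u)=F(F+u)^{-1}v,\qquad u>0 .
\]
If $F$ lies in a von Neumann algebra $\M$, then in an orthonormal basis of $\K$ the map $\Gamma(F)$ is a column with entries in $\M$. The following lemma is proved in the Appendix.

\begin{lemma}[cf.~\cite{OAa}]\label{lem:pur}
Let $F\in\M$ satisfy $0\le F\le1$.
\begin{enumerate}
\item $\Gamma(F)^\dagger\Gamma(F)=F$.
\item If $F=\sum_aF(a)$ is a finite sum of positive elements of $\M$, then there is a POVM $\{M(a)\}$ in $\M\,\bar\otimes\,B(\K)$ with $\Gamma(F)^\dagger M(a)\Gamma(F)=F(a)$ for all $a$.
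\item If $F$ is random, takes finitely many values and has mean $\bar F$, then
\[
\E\Bigl[\bigl(\Gamma(F)-\Gamma(\bar F)\bigr)^\dagger\bigl(\Gamma(F)-\Gamma(\bar F)\bigr)\Bigr]\le\eta(\bar F)-\E\,\eta(F).
\]
\end{enumerate}
\end{lemma}

Give each player $j$ a copy $\K^j$ of $\K$. For operators $F^j\in\M^j$ between $0$ and $1$, let $\Phi(F^1,\dots,F^k)$ be the vector in $\HH\otimes\K^1\otimes\dots\otimes\K^k$ given by
\[
(u_1,\dots,u_k)\longmapsto\prod_jF^j(F^j+u_j)^{-1}\,\psi .
\]
The enlarged algebras $\M^j\,\bar\otimes\,B(\K^j)$ commute with one another. For operators $M^j$ in these algebras, the vector $\Phi=\Phi(F^1,\dots,F^k)$ satisfies
\begin{equation}\label{eq:product}
\Big\langle\Phi\Big|\prod_jM^j\Big|\Phi\Big\rangle=\ex{\prod_j\Gamma(F^j)^\dagger M^j\,\Gamma(F^j)}.
\end{equation}

\section{Proof}\label{sec:proof}

We first show that an aborting strategy of large weight cannot have loss much below $\ve$. The bound does not depend on the answer sets or on the dimension.

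\begin{lemma}[\textbf{Main Lemma}]\label{lem:main}
If an aborting strategy for $G^n$ has weight $p>0$ and loss $\ell$, then
\[
\sqrt\ve\le\sqrt\ell+3\delta,\qquad\text{where}\quad\delta=\sqrt{\frac{k\ln(1/p)}{\lambda n}} .
\]
\end{lemma}

\begin{proof}
Let $W$ be the event that nobody aborts. Independently of the game, choose $\theta$ uniformly from $[0,1/k]^k$. Given $\theta$, choose independent labels $D_1,\dots,D_n\in\{0,1,\dots,k\}$ with
\[
\Pr[D_i=j\mid\theta]=\theta_j\quad(j\in[k]),\qquad\Pr[D_i=0\mid\theta]=1-\sum_j\theta_j .
\]
Put $R_i=(0,X_i)$ if $D_i=0$, and $R_i=(j,X_i^{-j})$ if $D_i=j\in[k]$. Write $R=(R_1,\dots,R_n)$, and let $R_{-i}$ be $R$ without its $i$th entry.

Given $R$, the instances are independent, and in each instance at most one question is undetermined. Hence $X^1,\dots,X^k$ are independent given $R$. Their conditional distributions do not depend on $\theta$. Setting $F^j_R=\E[F^j_{X^j}\mid R]$, we obtain the product form
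\begin{equation}\label{eq:rect}
\Pr[W\mid R]=\ex{\prod_jF^j_R}.
\end{equation}

In the rest of the proof, $i$ is uniform in $[n]$, $r$ is distributed as $R_{-i}$, and $x\sim\mu$ is independent of $(i,r)$. This is also the distribution of $(i,R_{-i},X_i)$. For $b\in\A^j$ define
\[
F^j_{i,r,x^j}(b)=\E\Bigl[\sum_{a:\,a_i=b}F^j_{X^j}(a)\Bigm|R_{-i}=r,\ X^j_i=x^j\Bigr],
\]
and put
\[
F^j_{i,r,x^j}=\sum_bF^j_{i,r,x^j}(b),\qquad
\bar F^j_{i,r,x^{-j}}=\sum_{x^j}\mu(x^j\mid x^{-j})\,F^j_{i,r,x^j}.
\]
The same conditional independence gives, for $b\in\A$,
\begin{equation}\label{eq:answers}
\Pr[W,\text{ the answers in instance $i$ are }b\mid R_{-i}=r,\ X_i=x]=\ex{\prod_jF^j_{i,r,x^j}(b^j)}.
\end{equation}

Define the unnormalized vectors
\[
\phi_{i,r,x}=\Phi\bigl(F^1_{i,r,x^1},\dots,F^k_{i,r,x^k}\bigr).
\]
Let $\phi^j_{i,r,x}$ be the same vector with the $j$th argument replaced by $\bar F^j_{i,r,x^{-j}}$. It does not depend on $x^j$. For a family of vectors $f=(f_{i,r,x})$, write $\av f^2=\E_{i,r,x}\|f_{i,r,x}\|^2$. The first claim says that no single player's question moves the vector much.

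\begin{claim}\label{claim:influence}
For every $j\in[k]$, we have $\av{\phi-\phi^j}^2\le\dfrac kn\,p\ln\dfrac1p$.
\end{claim}

\begin{proof}
Fix $j$ and define
\[
Z(R)=\ex{\eta(F^j_R)\prod_{h\ne j}F^h_R},\qquad P(\theta)=\E[Z(R)\mid\theta].
\]
The map $B\mapsto\langle\psi|B\prod_{h\neq j}F^h_R|\psi\rangle$ is a positive functional on $\M^j$ of total mass at most $1$. It induces a measure on the spectrum of $F^j_R$, which we complete to a probability measure by adding mass at $0$. By~\eqref{eq:rect} this measure has mean $\Pr[W\mid R]$. Jensen's inequality therefore gives $0\le Z(R)\le\eta(\Pr[W\mid R])$. Since $W$ is independent of $\theta$, a second application gives
\begin{equation}\label{eq:range}
0\le P(\theta)\le\eta(p).
\end{equation}

The labels are independent given $\theta$, and increasing $\theta_j$ moves probability from label $0$ to label $j$. By the product rule,
\begin{equation}\label{eq:russo}
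\frac{\partial P}{\partial\theta_j}=\sum_{i=1}^n\Bigl(\E[Z(R)\mid\theta,D_i=j]-\E[Z(R)\mid\theta,D_i=0]\Bigr).
\end{equation}

To evaluate the $i$th term, fix $R_{-i}=r$ and $X_i^{-j}=x^{-j}$. Abbreviate
\[
F=F^j_{i,r,x^j},\qquad \bar F=\bar F^j_{i,r,x^{-j}},\qquad Q=\prod_{h\ne j}F^h_{i,r,x^h}.
\]
Here $F$ is random through $x^j\sim\mu(\cdot\mid x^{-j})$ and has mean $\bar F$. If $D_i=0$ then $F^j_R=F$, and if $D_i=j$ then $F^j_R=\bar F$. In both cases the product of the other players' operators is the fixed operator $Q$, which is positive and commutes with $\M^j$. By Lemma~\ref{lem:pur}(1) and~(3),
\begin{align*}
\E_{x^j}\|\phi_{i,r,x}-\phi^j_{i,r,x}\|^2
&=\E_{x^j}\ex{\bigl(\Gamma(F)-\Gamma(\bar F)\bigr)^\dagger\bigl(\Gamma(F)-\Gamma(\bar F)\bigr)Q}\\
&\le\ex{\bigl(\eta(\bar F)-\E_{x^j}\eta(F)\bigr)Q}.
\end{align*}
The average of the last expression over $r$ and $x^{-j}$, given $\theta$, is the $i$th term of~\eqref{eq:russo}. Summing over $i$ and averaging over $\theta$ gives
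\[
n\av{\phi-\phi^j}^2\le\E_\theta\frac{\partial P}{\partial\theta_j}
=k\,\E\Bigl[P|_{\theta_j=1/k}-P|_{\theta_j=0}\Bigr]\le k\,\eta(p),
\]
where the last step uses~\eqref{eq:range}.
\end{proof}

Let $\chi_{i,r,K}$ be the mean of $\phi_{i,r,x}$ over $x\sim\mu(\cdot\mid K)$, and let $\chi$ denote the family $(\chi_{i,r,\kappa(x)})$. Apply~\eqref{eq:poincare} for each $(i,r)$ and average. Claim~\ref{claim:influence} gives
\begin{equation}\label{eq:close}
\av{\phi-\chi}\le\delta\sqrt p .
\end{equation}
We next use $\chi_{i,r,K}$ as the shared state in a strategy for $G_K$.

\begin{claim}\label{claim:round}
$\av{\sqrt{\ve_{\kappa(x)}}\;\phi}\le(\sqrt\ell+2\delta)\sqrt p$.
\end{claim}

\begin{proof}
Apply Lemma~\ref{lem:pur}(2) to $F^j_{i,r,x^j}=\sum_bF^j_{i,r,x^j}(b)$, obtaining a POVM $\{M^j_{i,r,x^j}(b)\}_b$. Let
\[
\Lambda_{i,r,x}=\sum_{b:\,V(x,b)=0}\ \prod_jM^j_{i,r,x^j}(b^j).
\]
Then $0\le\Lambda_{i,r,x}\le1$. By~\eqref{eq:product} and~\eqref{eq:answers},
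\begin{equation}\label{eq:loss}
\av{\Lambda^{1/2}\phi}^2=\E_i\Pr[W,\text{ instance $i$ is lost}]=\ell p .
\end{equation}

Fix $i,r,K$ with $\chi_{i,r,K}\ne0$. The normalization of this vector and the POVMs $M^j_{i,r,x^j}$ form a strategy for $G_K$: the state is fixed, and player $j$'s measurement depends only on $x^j$.

This strategy belongs to the model we fixed. For commuting operators this is immediate. In the finite-dimensional model, the ranges of player $j$'s finitely many maps $\Gamma(F^j_{i,r,x^j})$ span a finite-dimensional local space. The vector $\chi_{i,r,K}$ lies in the tensor product of these spaces, and compressing the POVMs to them changes no probability.

By the definition of $\ve_K$,
\[
\E_{x\sim\mu(\cdot\mid K)}\bigl\|\Lambda_{i,r,x}^{1/2}\,\chi_{i,r,K}\bigr\|^2\ge\ve_K\|\chi_{i,r,K}\|^2 ,
\]
which also holds when $\chi_{i,r,K}=0$. Average over $i,r,K$. Using the triangle inequality and~\eqref{eq:close} twice, we get
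\[
\av{\sqrt{\ve_{\kappa(x)}}\;\phi}
\le\av{\sqrt{\ve_{\kappa(x)}}\;\chi}+\delta\sqrt p
\le\av{\Lambda^{1/2}\chi}+\delta\sqrt p
\le\av{\Lambda^{1/2}\phi}+2\delta\sqrt p .
\]
The claim now follows from~\eqref{eq:loss}.
\end{proof}

To finish, let $\nu$ be as in Fact~\ref{fact:info}. Since $\E_r\|\phi_{i,r,x}\|^2=\Pr[W\mid X_i=x]$, the square of the left side of Claim~\ref{claim:round} equals $p\,\E_{x\sim\nu}\ve_{\kappa(x)}$. The triangle inequality in $\ell_2(\X)$ and Fact~\ref{fact:info} give
\[
\sqrt\ve=\sqrt{\E_{x\sim\mu}\ve_{\kappa(x)}}
\le\sqrt{\E_{x\sim\nu}\ve_{\kappa(x)}}+\sqrt{\frac{\ln(1/p)}n}
\le\sqrt\ell+3\delta .\qedhere
\]
\end{proof}

We now connect ordinary strategies to aborting ones. Fix a strategy for $G^n$. A \emph{test} is the following thought experiment, carried out after the players have measured their answers.
\begin{enumerate}
\item Public coins, independent of the game, determine a set $C\subseteq[n]$ with $|C|\le n/2$. Every player is told $X_C=(X_i)_{i\in C}$.
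\item The players run a protocol with classical broadcast messages and a fresh finite-dimensional entangled state. A player's actions may depend on the coins, on $X_C$, on that player's answers and on the earlier messages.
\item The coins, $X_C$ and the transcript determine whether the test accepts.
\end{enumerate}
Let $L$ be the fraction of all $n$ instances that are lost, and let $L'$ be the fraction lost among the instances outside $C$. Since $L\ge L'(1-|C|/n)$,
\begin{equation}\label{eq:LL}
L'\le2L\qquad\text{and}\qquad L'\le L+|C|/n .
\end{equation}

\begin{lemma}\label{lem:test}
Suppose a test accepts with probability $q>0$ and has at most $N$ possible transcripts for each value of the coins and $X_C$. Then
\[
\sqrt\ve\le\sqrt{\E[L'\mid\mathrm{accept}]}+3\sqrt{\frac{2k\ln(N/q)}{\lambda n}} .
\]
\end{lemma}

\begin{proof}
Fix a value $w$ of the coins and $X_C$, and fix a transcript $z$. Let $\xi$ be the fresh entangled state. Composing player $j$'s local operations along $z$ gives an operator $0\le T^j_{w,z,a^j}\le1$, where $a^j$ is that player's answer string. Given all the answers, the transcript $z$ has probability $\langle\xi|\bigotimes_jT^j_{w,z,a^j}|\xi\rangle$.

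For a string $b$ of answers outside $C$, give player $j$ the operator
\[
\sum_{a:\ a_{[n]\setminus C}=b}A^j_{X^j}(a)\otimes T^j_{w,z,a},
\]
with the questions in $C$ fixed by $w$. With the state $\psi\otimes\xi$, these operators form an aborting strategy for the $n-|C|\ge n/2$ remaining instances. Its weight is $p_{w,z}=\Pr[z\mid w]$, and its loss is $\E[L'\mid w,z]$.

Apply Lemma~\ref{lem:main} to each pair $(w,z)$ of positive probability, and average conditioned on acceptance. We have $\E[1/p_{w,z}\mid\mathrm{accept}]\le N/q$. The lemma follows by concavity of the square root and the logarithm.
\end{proof}

The two parts of the theorem come from two choices of test.

\begin{proof}[Proof of Theorem~\ref{thm:main}, part 1]
Consider a strategy that wins $G^n$ with probability $v>0$. Put
\[
m=\lceil16/\ve\rceil,\qquad t=\left\lceil\log_2\frac8{\ve v}\right\rceil,\qquad B=\frac{s+k\ln(2/\ve)}{\sqrt\ve}\geq1 .
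\]
The test has $t$ independent stages. In each stage the coins select $m$ independent uniform indices, and the players use Fact~\ref{fact:search} to search for a lost instance among them. Player~1 announces the result. The test accepts if no stage reports a loss. The set $C$ consists of all selected indices.

Queries are simulated as in~\cite{BCW}. Player~1 sends the index register and a work register to each other player in turn. That player adds the indexed answer into the work register and returns both. Player~1 knows $X_C$ and evaluates the predicate, and a second pass clears the work registers. One query costs $O(k\log m+\log|\A|)$ qubits. Teleportation replaces each qubit by two classical bits, so $\ln N=O(tB)$.

We claim that
\begin{equation}\label{eq:t}
t=\Omega\left(\frac{\lambda\ve n}{kB}\right).
\end{equation}
If $tm>n/2$, then $t>\ve n/34$ and~\eqref{eq:t} holds. Assume therefore that $tm\le n/2$, so that $|C|\le n/2$.

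The test always accepts when $L=0$. Hence $q\ge v$ and $\ln(N/q)=O(tB)$. For fixed questions and answers with $L\ge\ve/8$, each stage reports a loss with probability at least $\frac23(1-e^{-2})>\frac12$. Thus
\[
\E[L\mid\mathrm{accept}]\le\frac\ve8+\frac{2^{-t}}v\le\frac\ve4 ,
\]
and $\E[L'\mid\mathrm{accept}]\le\ve/2$ by~\eqref{eq:LL}. Lemma~\ref{lem:test} now gives $\ve=O(ktB/(\lambda n))$, which is~\eqref{eq:t}.

Since $t\le\log_2(16/(\ve v))$, there is an absolute constant $c>0$ such that, for every $n$,
\[
\omega(G^n)\le\frac{16}\ve\exp\left(-\frac{c\lambda\ve n}{kB}\right).
\]
Playing independent copies of a strategy shows that $\omega(G^n)^h\le\omega(G^{nh})$. Apply the bound to $G^{nh}$, take $h$th roots and let $h\to\infty$. This removes the factor $16/\ve$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}, part 2]
We must bound $v=\Pr[L\le\ve-\gamma]$, so we may assume $\gamma\le\ve$. Put
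\[
T=\frac{\lambda\gamma^2n}{1152\,ks},\qquad q_t=\E\bigl[(1-L/2)^t\bigr].
\]
Note that $T\le\gamma n/4$.

For an integer $0\le t\le T$, use the following test. The coins select $t$ independent uniform indices, which form $C$, and one fair bit for each selection. The players announce their answers at these indices. The test accepts if, for every selection, the instance is won or the bit is $1$.

Given the questions and answers, the test accepts with probability $(1-L/2)^t$. Its overall acceptance probability is therefore $q_t\ge2^{-t}$, and
\begin{equation}\label{eq:moment}
q_{t+1}=q_t\left(1-\tfrac12\E[L\mid\mathrm{accept}]\right).
\end{equation}
We may take $N=|\A|^t$, so $\ln(N/q_t)\le ts$. Lemma~\ref{lem:test} gives
\[
\sqrt\ve-\sqrt{\E[L'\mid\mathrm{accept}]}\le3\sqrt{\frac{2kTs}{\lambda n}}=\frac\gamma8 .
\]
Both square roots on the left are at most $1$, so $\E[L'\mid\mathrm{accept}]\ge\ve-\gamma/4$. By~\eqref{eq:LL}, $\E[L\mid\mathrm{accept}]\ge\ve-\gamma/2$.

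Let $\tau=\lfloor T\rfloor+1$. Iterating~\eqref{eq:moment} from $q_0=1$ yields
\[
v\left(1-\frac\ve2+\frac\gamma2\right)^{\tau}\le q_\tau\le\left(1-\frac\ve2+\frac\gamma4\right)^{\tau}.
\]
The base on the left is at most $1$. Hence $v\le(1-\gamma/4)^\tau\le e^{-\gamma T/4}$, as required.
\end{proof}

Finally, we show that $\bar\omega$ cannot be replaced by $\omega$ in Lemma~\ref{lem:main}, even if $\lambda$ is replaced by another positive constant depending only on $\mu$. The example is of the kind used in~\cite{FV,HHR}, and its proof is in the Appendix.

\begin{prop}\label{prop:limit}
Let $\mu$ be uniform on $\{(1,0,0),(0,1,0),(0,0,1)\}$. For every positive multiple $n$ of $3$ there is a game $H_n$ with question distribution $\mu$ and $\omega(H_n)\le2/3$, such that $(H_n)^n$ has an aborting strategy of weight at least $(n+1)^{-2}$ and loss $0$.
\end{prop}

The answer sets of $H_n$ grow with $n$, so this is not a counterexample to parallel repetition for a fixed game.

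\subsection*{Conclusion and open problems}

Parallel repetition reduces the value of every connected game exponentially, provided that value is below $1$. This holds for any number of players and in both models of entanglement. Several questions remain.
\begin{enumerate}
\item Does $\omega(G^n)$ decay exponentially for every disconnected game with $\omega(G)<1$? We do not know whether it always tends to $0$. By Proposition~\ref{prop:limit}, an analogue of the main lemma would have to depend on more than $\mu$.
\item Can the dependence on $\lambda$ be removed for connected games with $k\ge3$, as it can for two finite-dimensional players~\cite{OAb}?
\item For a fixed connected question distribution, can $\ve^{3/2}$ be improved to $\ve$?
\end{enumerate}

\appendix
\section*{Appendix}

\begin{proof}[Proof of Lemma~\ref{lem:pur}]
\emph{Part 1.} For $t\in[0,1]$, let $g_t\in\K$ be the function $u\mapsto t/(t+u)$. Then $\|g_t\|^2=t$, and the spectral theorem gives $\Gamma(F)^\dagger\Gamma(F)=F$.

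\emph{Part 2.} Put $h_t=g_t/\sqrt t$ for $t>0$, and let $h_0$ be any unit vector. Applying the coordinates of $t\mapsto h_t$ to $F$ by the Borel functional calculus gives an isometry $U:\HH\to\HH\otimes\K$. Its entries lie in $\M$, and $\Gamma(F)=UF^{1/2}$.

Since $0\le F(a)\le F$, there is a unique positive $N(a)\in\M$, supported on the support of $F$, with $F(a)=F^{1/2}N(a)F^{1/2}$. This is the standard factorization of dominated operators; in finite dimension, $N(a)=F^{-1/2}F(a)F^{-1/2}$ with the inverse taken on the support. The operators $N(a)$ sum to the support projection of $F$. Fix an outcome $a_0$ and add the projection onto $\ker F$ to $N(a_0)$, so that $\{N(a)\}$ becomes a POVM. Define
\[
M(a)=UN(a)U^\dagger+\mathbf 1[a=a_0]\,(1-UU^\dagger).
\]
This is a POVM in $\M\,\bar\otimes\,B(\K)$, and $\Gamma(F)^\dagger M(a)\Gamma(F)=F^{1/2}N(a)F^{1/2}=F(a)$.

\emph{Part 3.} Fix $u>0$ and write $S=(F+u)^{-1}$, $\bar S=(\bar F+u)^{-1}$ and $\Delta=F-\bar F$. Then
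\[
FS-\bar F\bar S=u(\bar S-S)=uS\Delta\bar S .
\]
Since $uS^2\le S$,
\[
(FS-\bar F\bar S)^\dagger(FS-\bar F\bar S)=u^2\,\bar S\Delta S^2\Delta\bar S\le u\,\bar S\Delta S\Delta\bar S .
\]
Using the resolvent identity twice gives $S=\bar S-\bar S\Delta\bar S+\bar S\Delta S\Delta\bar S$. As $\E\Delta=0$, we get $\E[\bar S\Delta S\Delta\bar S]=\E S-\bar S$. The left side of the desired inequality is therefore at most
\[
\int_0^\infty u\,\bigl(\E S-\bar S\bigr)\,du .
\]
For every $\rho>0$,
\[
\int_0^\rho u(F+u)^{-1}du=\rho-F\ln\rho-F\ln(1+F/\rho)-\eta(F).
\]
Take expectations and subtract the same identity for $\bar F$. The first two terms cancel, and the third tends to $0$ in norm as $\rho\to\infty$. The integral thus equals $\eta(\bar F)-\E\,\eta(F)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:limit}]
In $H_n$, player $j$ answers with a set $S^j\subseteq[n-1]$. The players win if the three sets are pairwise disjoint and $|S^j|=n/3-x^j$ for each $j$.

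Take any strategy and run it on the tuple $(0,0,0)$, which lies outside the support of $\mu$. Let $E_j$ be the event that the two players other than $j$ output disjoint sets of size $n/3$. The joint distribution of their answers does not depend on player $j$'s question. So $\Pr[E_j]$ is at least the winning probability on the tuple whose $1$ is in position $j$. The three events cannot all occur, because the ground set has only $n-1$ elements. Hence $\sum_j\Pr[E_j]\le2$, and $\omega(H_n)\le2/3$.

In $(H_n)^n$, let player $j$ abort unless $X^j$ has exactly $n/3$ ones. There are at most $(n+1)^2$ possible triples of counts, and the balanced triple is the most likely. The weight is therefore at least $(n+1)^{-2}$. In instance $i$, player $j$ outputs $\{i'\ne i:X^j_{i'}=1\}$, identifying $[n]\setminus\{i\}$ with $[n-1]$ in increasing order. If nobody aborts, these sets are disjoint and have the required sizes in every instance.
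\end{proof}

\end{document}
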